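\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.1cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\av}{av}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Holomorphic automorphisms of algebraic tori]{Density of shears and compact group actions on algebraic tori of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
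We prove that shears and monomial maps generate a dense subgroup of the holomorphic automorphism group of $(\C^*)^n$, for every $n$. This follows from an approximation theorem for Runge embeddings of large Reinhardt domains, which assumes neither an isotopy to the inclusion nor preservation of volume. The same method shows that every action of a compact group on $(\C^*)^n$ by holomorphic automorphisms is isomorphic to the restriction of an algebraic action to an invariant domain. If the group acts irreducibly on the first rational homology, the action is algebraic in suitable global coordinates.
\end{abstract}
\maketitle

\section{Introduction and statement of main results}

By the work of Anders\'en \cite{A1} and Anders\'en--Lempert \cite{AL}, every holomorphic automorphism of $\C^n$, $n\ge2$, is a limit of compositions of explicit elementary automorphisms. As Forstneri\v c and Rosay \cite{FR} made clear, the proof has two ingredients. Rescaling connects any automorphism to a linear map, and the vector field generating this isotopy is approximated by sums of complete fields.

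We study the same problem for the torus $X=(\C^*)^n$. Here one has the \emph{monomial maps}, which form the group $\GL_n(\Z)$, and the \emph{shears}
\[
z\longmapsto\bigl(z_1e^{v_1z^m},\dots,z_ne^{v_nz^m}\bigr),\qquad m\in\Z^n,\quad v\in\C^n,\quad m\cdot v=0 .
\]
The shears with $m=0$ are the translations. It is an old question whether these maps account for all holomorphic automorphisms of $X$; for background see \cite{RR,N2,A2}. Peschl and Nishimura treated the automorphisms of $\C^2$ that preserve both axes and have constant Jacobian, see \cite{N1}. Anders\'en \cite{A2} classified the complete algebraic vector fields on $X$. Subgroups generated by simple automorphisms of $X$ are also the subject of the recent preprint \cite{Pre}, which we do not use.

The second ingredient of the Euclidean proof is available: Varolin \cite{Va} established the volume density property for the Haar form $\Omega=\bigwedge dz_a/z_a$. However, this property only applies to automorphisms that preserve $\Omega$ and can be reached from the identity by an isotopy. Preservation of $\Omega$ up to sign is itself stated as a conjecture in \cite[Sect.~2.1]{FK}. Even granting it, the isotopy is missing, because $X$ has no rescalings. Our main result answers the question, with generation understood in the topological sense of \cite{A1,AL}.

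\begin{thm}[Density of shears]\label{thm:density}
For every $n$, the shears and the monomial maps generate a dense subgroup of $\Aut\bigl((\C^*)^n\bigr)$ in the compact-open topology.
\end{thm}

We deduce it from a statement about bounded domains. Write $z=e^\zeta$ and $\zeta=x+i\theta$, and let $U_S=\{|x|<S\}\subset X$. A domain in $X$ is \emph{Runge} if $\mathcal O(X)$ is dense in its space of holomorphic functions.

\begin{thm}[Approximation of Runge embeddings]\label{thm:runge}
There are $c,S_0>0$, depending only on $n$, with the following property. Let $S\ge S_0$, and let $f:U_S\to X$ be an injective holomorphic map which is homotopic to the inclusion and has Runge image. Then there is a composition of shears $\Theta$ such that, in the coordinates $\zeta$,
\[
|\Theta\circ f-\id|\le e^{-cS}\quad\text{on }U_{cS}.
\]
\end{thm}

The error cannot be made better than exponential, see Example~\ref{ex:rate}. Theorem~\ref{thm:density} determines the connected components of $\Aut(X)$ and implies the statement about $\Omega$, see Corollary~\ref{cor:components}.

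The proof is compatible with compact symmetry groups. Recall that $\C^n$ carries non-linearisable holomorphic actions of finite groups for $n\ge4$, by Derksen and Kutzschebauch \cite{DK}. For tori we obtain:

\begin{thm}[Compact group actions]\label{thm:groups}
Let a compact group $G$ act continuously on $X$ by holomorphic automorphisms. Then there are a continuous homomorphism $\alpha:G\to X\rtimes\GL_n(\Z)$ and an injective holomorphic map $\Phi:X\to X$ with $\Phi\circ k=\alpha(k)\circ\Phi$ for all $k\in G$. If $G$ acts irreducibly on $H_1(X,\mathbb Q)$, then $\Phi$ can be chosen to be an automorphism.
\end{thm}

We do not know whether $\Phi$ can always be chosen surjective.

To prove Theorem~\ref{thm:runge}, we enlarge the image of a smaller tube through pseudoconvex domains until it becomes a standard domain $U_R$, and we follow the complete K\"ahler--Einstein metrics of these domains. There are three steps.

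The \emph{Renewal Theorem} of Section~\ref{sec:renewal} concerns charts by large Reinhardt domains in which the metric is comparable to a flat one. It replaces any such chart by one with a universal comparison constant. The scheme is modelled on harmonic radius arguments \cite{An}. The new coordinates are quotients of peak sections, as in the work of Tian \cite{Ti} and Donaldson--Sun \cite{DS}.

The \emph{Persistence Theorem} of Section~\ref{sec:persistence} shows that a fixed proportion of each chart stays inside all later charts. This is the main difficulty. The number of renewals is not bounded in terms of $S$, and the charts may grow in some directions while they stall in others. The argument uses a Hartogs-type extension of Laurent series and the Chern--Levine--Nirenberg inequality.

The \emph{Straightening Theorem} of Section~\ref{sec:straight} runs through the charts backwards and removes the accumulated distortion by shears. Theorems~\ref{thm:runge} and \ref{thm:density} are then proved in Section~\ref{sec:main}, and Theorem~\ref{thm:groups} in Section~\ref{sec:groups}.

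\part{Tools}

\section{Notation and function theory on tubes}

The letters $c,C$ and the symbols $\lesssim,\asymp,O(\cdot)$ refer to positive constants that depend only on $n$ and on the constants fixed in the statement being proved. For sets, $B\asymp B'$ means $cB\subset B'\subset CB$. Averages for Haar measure are denoted by $\av$.

We identify $X$ with $\C^n/2\pi i\Z^n$ and write it additively. Put $T=\{x=0\}$ and $U(B)=\{x\in B\}$ for $B\subset\R^n$. A holomorphic map $\gamma:U(B)\to X$ is \emph{standard} if it is homotopic to the inclusion. In that case $\gamma-\id$ lifts to a holomorphic map to $\C^n$. Jacobians are taken with respect to $\zeta$. A shear has the form $\zeta\mapsto\zeta+z^mv$ and has Jacobian $1$.

\subsection{Ellipsoids}
Ellipsoids $B\subset\R^n$ are open and centred at $0$. Each defines a Hermitian norm $|\cdot|_B$ on $\C^n$, on its dual and on their exterior powers, and a flat K\"ahler form $\omega_B$. Let $\lambda_1(B)\le\dots\le\lambda_n(B)$ be the successive minima of the lattice of integral covectors. For the ball of radius $S$ they all equal $S$. Minkowski's second theorem \cite{Ca} gives
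\begin{equation}\label{eq:mink}
\vol B\asymp\lambda_1\cdots\lambda_n,\qquad |m_1\wedge\dots\wedge m_k|_B\gtrsim\lambda_1\cdots\lambda_k
\end{equation}
for independent integral covectors $m_l$. For a rational subspace $E\subset\R^n$, let $T_E\subset T$ be the image of $iE$.

\begin{lemma}\label{lem:diam}
Let $k<n$, let $m_1,\dots,m_k$ be independent integral covectors with $|m_l|_B\lesssim\lambda_l$, and let $E$ be their common kernel. Then the intrinsic diameter of $T_E$ for $\omega_B$ is $O(1/\lambda_{k+1})$.
\end{lemma}
\begin{proof}
A non-trivial character of $T_E$ is the restriction of an integral covector $m$. Its norm is $|m_1\wedge\dots\wedge m_k\wedge m|/|m_1\wedge\dots\wedge m_k|\gtrsim\lambda_{k+1}$. By transference \cite{Ca}, the covering radius of a lattice times the first minimum of its dual is $O(1)$.
\end{proof}

In particular, if $\lambda_1(B)\ge1$, the covering of $U(B)$ by $B+i\R^n$ has a fundamental domain of bounded $\omega_B$-diameter. Local estimates on $U(B)$ are always made on balls in this covering.

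\subsection{Holomorphic and plurisubharmonic functions}

\begin{lemma}\label{lem:laurent}
Assume $\lambda_1(B)\ge1$.
\begin{enumerate}
\item Let $f=\sum f_mz^m$ be holomorphic on $U(B)$ with $|\re f|\le1$. Then any partial sum over exponents with $|m|_B\ge\mu>0$ is $O(e^{-\mu/4})$ on $U(B/2)$, together with its first derivatives.
\item Let $\gamma:U(B)\to U(B')$ be standard with $\gamma(0)=0$. Then $B\subset B'$, and $|\gamma-\id|_{B'}\lesssim e^{-\lambda_1(B)/4}$ on $U(B/2)$, together with first derivatives.
\item If $\gamma$ is standard and $\eta$ is a holomorphic form with constant coefficients, then $\av_T\gamma^*\eta=\eta$. In particular the Jacobian of $\gamma$ has mean $1$ on $T$.
\end{enumerate}
\end{lemma}
\begin{proof}
On the torus over $x$, the $m$-th Fourier coefficient of $2\re f$ is $f_me^{m\cdot x}+\bar f_{-m}e^{-m\cdot x}$. Comparing two opposite points $x$ gives $|f_m|\lesssim e^{-|m|_B}$ for $m\ne0$. There are $O(R^n)$ exponents of norm at most $R$ when $R\ge1$, so (1) follows. In (2), the mean of $\re\gamma$ on the torus over $x\in B$ is $x+x_0\in B'$, with $x_0$ constant. By symmetry $B\subset B'$, and (1) applies to $\gamma-\id$. Part (3) holds because $\gamma^*\eta-\eta$ is exact.
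\end{proof}

\begin{lemma}\label{lem:psh}
Assume $\lambda_1(B)\ge1$, and let $u$ be plurisubharmonic on $U(B)$.
\begin{enumerate}
\item If $u\le0$ on $T$ and $u\le1$ everywhere, then $u\le|x|_B$.
\item If $u\le H$ and $\sup_Tu\ge-H$, then $\av_{U(B)}|u|\lesssim H$ and $\av_{U(B/2)}u^2\lesssim H^2$.
\item $\sup_{U((1-\delta)B)}u\lesssim\delta^{-2n}\av_{U(B)}u^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both the maximum and the mean of $u$ on the torus over $x$ are convex in $x$. The first fact gives (1). The $L^2$ bound in (2) is the usual compactness property of the non-positive plurisubharmonic function $u-H$. The torus mean $a(x)$ of $u-H$ is convex and non-positive. Hence $a(x)\le a(0)/2$ on $B/2$ and $a(x)\ge2a(0)$ on $B$, which gives the $L^1$ bound. Part (3) is the sub-mean value inequality.
\end{proof}

\section{K\"ahler--Einstein metrics}\label{sec:KE}

A pseudoconvex domain $D\Subset X$ carries a unique complete K\"ahler metric $\omega$ with $\operatorname{Ric}\omega=-\omega$, by Cheng--Yau \cite{CY2} and Mok--Yau \cite{MY}. In local coordinates $\omega=i\partial\bar\partial\psi$, where $\psi=\log\det(\omega_{a\bar b})$ will be called the \emph{potential}. We use the following standard facts about metrics with $\operatorname{Ric}\omega=-\omega$. In the last three, the metric is complete.
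\begin{itemize}
\item[(K1)] \emph{Schwarz lemma for volume forms} \cite{MY}. If such a metric is defined on the unit ball of $\C^n$, its potential at the centre is at most $C$.
\item[(K2)] \emph{Regularity} (Evans--Krylov, see \cite{Wa}). On a ball where $\omega$ is uniformly equivalent to the Euclidean metric, all derivatives of the potential satisfy interior bounds. The potential is real-analytic.
\item[(K3)] \emph{Gradient estimate} \cite{CY1}. A positive harmonic function $u$ on a geodesic ball of radius $r\le1$ satisfies $|du|\lesssim u/r$ at the centre.
\item[(K4)] \emph{Comparison theorems} \cite{Li}. The Laplacian and Bishop--Gromov comparison theorems hold. If $u\ge0$ and $\Delta u\ge-Cu$, then $u(y)$ is bounded by a constant times the average of $u$ over the unit ball about $y$.
\item[(K5)] A bounded holomorphic section of $K_D^{\nu}\otimes L$, with $L$ unitary flat, has covariant derivative bounded in terms of $\nu$ and its supremum. This follows from (K4) and the Bochner formulae, cf.\ \cite[Prop.~2.1]{DS}.
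\end{itemize}

\begin{lemma}\label{lem:cont}
Let $\rho$ be a smooth strictly plurisubharmonic exhaustion of $X$, and let $\omega_t$ be the complete K\"ahler--Einstein metric on the components of $\{\rho<t\}$. As $t'\to t$, the metric $\omega_{t'}$ converges smoothly to $\omega_t$ on compact subsets of $\{\rho<t\}$.
\end{lemma}
\begin{proof}
Let $\psi_t$ be the potential in the coordinates $\zeta$. We claim that, locally uniformly in $t$,
\begin{equation}\label{eq:bdry}
\psi_t=-(n+1)\log(t-\rho)+\log\bigl(t-\rho+|\partial\rho|^2\bigr)+O(1).
\end{equation}
Fix a point $y$ and put $\delta=t-\rho(y)>0$. The set $\{\rho<t\}$ contains a polydisc about $y$ with $n-1$ radii $c\sqrt\delta$ and one radius $c\delta/(\sqrt\delta+|\partial\rho(y)|)$. So (K1) gives the upper bound.

By (K3) for the bounded functions $z_a$, the metric $\omega_t$ dominates a multiple of the Euclidean metric. Let $P$ be the Levi polynomial of $\rho$ at $y$, with $P(y)=0$. On a geodesic ball of fixed radius about $y$ we then have $\re(\delta-P)\ge\delta/2+c|\zeta-y|^2$. Thus $\delta/(\delta-P)$ and $(\zeta_a-y_a)/\sqrt{\delta-P}$ are bounded on this ball. By (K3), $|\partial\rho|_{\omega_t}\lesssim\delta$ and $|d\zeta_a|_{\omega_t}\lesssim\sqrt\delta$ at $y$. This gives the lower bound in \eqref{eq:bdry}.

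By (K2), every sequence $t'\to t$ has a subsequence along which $\psi_{t'}$ converges smoothly to a solution of $\det(\psi_{a\bar b})=e^\psi$ satisfying \eqref{eq:bdry}. If $\psi,\psi'$ are two such solutions, then $(1-\varepsilon)\psi-\psi'$ tends to $-\infty$ at the boundary. At its maximum we have $(1-\varepsilon)^ne^\psi\le e^{\psi'}$. Hence $(1-\varepsilon)\psi-\psi'\le-n\log(1-\varepsilon)-\varepsilon\inf\psi$ everywhere. Letting $\varepsilon\to0$ and exchanging the two solutions gives $\psi=\psi'$.
\end{proof}

\begin{rem}\label{rem:glue}
Let $D'\Subset D''$ be sublevel sets of smooth strictly plurisubharmonic exhaustions $\rho',\rho''$. Take a regularised maximum of $\rho'$ and $\chi\circ\rho''$, where $\chi$ is convex, strictly increasing, very negative on $\rho''(\overline{D'})$ and of rapid growth afterwards. This is an exhaustion of the same kind. Its sublevel sets include $D'$, $D''$ and all larger sublevel sets of $\rho''$.
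\end{rem}

\part{Proof of the main result}

\section{Renewal of charts}\label{sec:renewal}

Let $D\Subset X$ be a pseudoconvex domain containing $0$, with K\"ahler--Einstein metric $\omega$. Let $d$ be the distance from $0$.

\begin{defi}
An \emph{$A$-chart} of $D$ is a pair $(g,B)$, where $B$ is an ellipsoid and $g$ is a standard injective map from a neighbourhood of $\overline{U(B)}$ to $D$, such that $g(0)=0$ and $A^{-1}\omega_B\le g^*\omega\le A\omega_B$ on $\overline{U(B)}$.
\end{defi}

In this section we show that an $A$-chart with $\lambda_1(B)$ large can be traded for a chart with a universal constant. Constants depend on $A$, and $o(1)$ refers to $\lambda_1(B)\to\infty$. We use real-linear coordinates in which $B$ is the unit ball. The diameter of $T$ is then $o(1)$.

\subsection{Peak sections}
By (K2), the potential $\psi$ of $g^*\omega$ equals $u(x)+o(1)$ on $\{|x|\le3/4\}$, where $u$ is its torus mean. The function $u$ has bounded derivatives and is uniformly convex. Put $\beta=\nabla u(0)/2$ and $\zeta_0=0$. For an integer $\nu$ and $0\le a\le n$ set
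\[
s_a=\exp\bigl(\nu u(0)/2+\nu\beta\cdot\zeta+\zeta_a\bigr)\,(d\zeta_1\wedge\dots\wedge d\zeta_n)^{\nu}.
\]
Since $g$ is standard and injective, $s_a$ is a section of $K_D^\nu\otimes L_a$ over the chart, where $L_a$ is a unitary flat line bundle defined on all of $X$.

\begin{lemma}\label{lem:peak}
There is $r>0$ such that the following holds for each sufficiently large $\nu$, once $\lambda_1(B)$ is large in terms of $\nu$. There are holomorphic sections $\sigma_a$ of $K_D^\nu\otimes L_a$ on $D$ with $|\sigma_a|\le C_\nu e^{-d}$ and $\sigma_a=(1+o(1))s_a$ on $g(U(rB))$.
\end{lemma}
\begin{proof}
We have $e^{-C\nu|x|^2}\lesssim|s_a|^2\lesssim e^{-c\nu|x|^2}$ for $|x|\le3/4$. Let $\chi(x)$ be a cut-off function supported in this region and equal to $1$ for $|x|\le1/2$. Put $F=\bar\partial(\chi s_a)$.

The metric is complete and $K_D^{\nu-1}\otimes L_a$ has curvature $(\nu-1)\omega$. By the Bochner--Kodaira inequality \cite[Ch.~VIII]{De}, the Laplacian $\Box$ on $(0,1)$-forms with values in $K_D^\nu\otimes L_a$ is at least $\nu-1$. Put $\tau=\Box^{-1}F$ and $w=\bar\partial^*\tau$, so that $\bar\partial w=F$. With $\mathcal D=\bar\partial+\bar\partial^*$, a bounded Lipschitz function $\phi$ satisfies Agmon's identity
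\[
\|\mathcal D(e^\phi\tau)\|^2=\re\langle F,e^{2\phi}\tau\rangle+\|[\mathcal D,e^\phi]\tau\|^2 .
\]
Take $\phi=\kappa\min(d,R)$ with $\kappa$ fixed, and let $R\to\infty$. For $\nu$ large in terms of $\kappa$ the last term is absorbed. Since $d$ is bounded on the chart, we obtain
\[
\int_D|w|^2e^{2\kappa d}\,\omega^n\lesssim e^{-c\nu}\vol g(U(B)).
\]

The unit ball about $0$ has volume $\gtrsim\vol g(U(B))$. By Bishop--Gromov, the unit ball about $y$ has volume $\gtrsim e^{-Cd(y)}\vol g(U(B))$. For a suitable $\kappa=\kappa(n)$, the mean value inequality therefore gives $|\chi s_a-w|\le C_\nu e^{-d}$.

The sub-mean value inequality on Euclidean balls of radius $1/\nu$ gives $|w|^2\lesssim\nu^{2n}e^{-c\nu}$ for $|x|\le1/4$. Hence $|w/s_a|\le1/2$ on $U(2rB)$, for some $r$ independent of $\nu$. By Lemma~\ref{lem:laurent}, $w/s_a$ is constant up to $o(1)$ on $U(rB)$. A bounded multiple of $\chi s_a-w$ is the required section.
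\end{proof}

\subsection{The associated coordinates}\label{subsec:frame}
We fix a large $\nu$; one more condition on it, depending only on $A$, appears below. Define closed meromorphic $1$-forms $d\xi_a=d\log(\sigma_a/\sigma_0)$, $1\le a\le n$. We regard $d\xi$ as a vector-valued form, so that $g^*d\xi=d\zeta+o(1)$ near $T$. The Wronskian
\[
W=\sigma_0\cdots\sigma_n\,\det d\xi
\]
is a holomorphic section of a flat twist of $K_D^{\nu(n+1)+1}$. By (K5), the sections $\sigma_a$ and $W$ are bounded together with their covariant derivatives. Put
\[
Q=c\,|\sigma_0\cdots\sigma_nW|\le1,\qquad N=2\nu(n+1)+1 .
\]
These data have the following properties.
\begin{itemize}
\item[(F1)] The sets $\{Q\ge\varepsilon\}$ are compact. If $\psi$ is a local potential, then $\log Q+N\psi/2$ is locally the logarithm of the modulus of a holomorphic function.
\item[(F2)] On $\{Q>0\}$ the vector fields dual to $d\xi$ commute. Their flow, written $y\mapsto y+t$, is defined for $|t|_B\le cQ(y)^{n+1}$. For these $t$, it changes each of $|\sigma_a|$ and $|W|$ by a factor of at most $2$.
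\end{itemize}
For (F2), note that $|\sigma_a|,|W|\gtrsim Q$. Thus $|d\xi|\lesssim Q^{-1}$ and $|\det d\xi|\gtrsim Q$, and the dual fields have length $O(Q^{-n})$. The functions $|\sigma_a|$ and $|W|$ are Lipschitz, so these bounds hold on the geodesic ball of radius $cQ(y)$ about $y$.

\subsection{The new chart}

\begin{thm}[Renewal Theorem]\label{thm:renewal}
There is $A_0=A_0(n)\ge1$ with the following property. Let $(g,B)$ be an $A$-chart of $D$ with $\lambda_1(B)$ sufficiently large in terms of $A$. Then $D$ has an $A_0$-chart $(g',B')$ such that, with constants depending on $A$,
\[
g'^*d\xi=d\zeta,\qquad Q\circ g'\gtrsim1,\qquad B'\asymp B,\qquad g(U(cB))\subset g'(U(B')).
\]
\end{thm}

\begin{proof}
It suffices to consider a sequence of $A$-charts of varying domains, with $\lambda_1(B)\to\infty$, and to prove the assertion along a subsequence. We normalise $B$ to be the unit ball, and we assume that the potentials of $g^*\omega$ converge. Let $\Gamma:U(rB/2)\to D$ be the local inverse of $\xi$, so that $\Gamma(0)=0$ and $\Gamma^*d\xi=d\zeta$. It is standard, and $g^{-1}\circ\Gamma\to\id$.

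\emph{Step 1: continuation of $\Gamma$.} On $U(rB/2)$ the potentials of $\Gamma^*\omega$ converge to a function $u(x)$, and $-\log Q\circ\Gamma$ converges to
\[
v(x)=\tfrac N2u(x)-2\nu(n+1)\beta\cdot x-2(x_1+\dots+x_n)+\text{const}.
\]
The gradient of $v$ at $0$ is bounded independently of $\nu$, and its Hessian is $\gtrsim\nu$. We take $\nu$ so large that $v$ has a critical point $x_*\in rB/4$.

Call a bounded convex open set $O\ni x_*$ \emph{admissible} if, far out in the sequence, $\Gamma$ continues to a map $U(O)\to D$ and $Q\circ\Gamma$ has a fixed positive lower bound there. On such a set $\Gamma^*\omega$ is uniformly equivalent to the Euclidean metric. By (K2) and analyticity, its potentials converge smoothly on compact sets to a strictly convex continuation of $u$. By (F1), $-\log Q\circ\Gamma$ converges to the corresponding continuation of $v$.

Call $t>v(x_*)$ \emph{good} if $K_t=\{v\le t\}$ is compact in some admissible set. By convexity, $K_t$ does not depend on that set. Values close to $v(x_*)$ are good. Suppose that the good values have a finite supremum $t_*$. Since $v$ grows at least linearly, $K=\bigcup_{t<t_*}K_t$ is bounded. By (F2), the rule $\Gamma(\zeta+s)=\Gamma(\zeta)+s$ continues $\Gamma$ to the $\varepsilon$-neighbourhood of $K_t$, with $\varepsilon$ independent of $t<t_*$. This neighbourhood is admissible, and it contains $\overline K$ when $t$ is close to $t_*$. Then values slightly above $t_*$ are good, a contradiction.

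Thus $v$ is an exhaustion of the convex open set $O=\bigcup_tK_t$, which contains $rB/2$. All relatively compact convex neighbourhoods of $x_*$ in $O$ are admissible.

\emph{Step 2: $\Gamma$ is injective over admissible sets.} Lift $\Gamma$ to a map $\tilde\Gamma$ between the coverings in $\C^n$. Suppose $\tilde\Gamma(\zeta+\tau)=\tilde\Gamma(\zeta)$ at one point. The functions $|\sigma_a/\sigma_0|$ show that $\re\tau=0$. Since $\Gamma^*d\xi=d\zeta$, the equality then holds for all $\zeta$. But $\tilde\Gamma-\id$ is periodic, hence bounded in the imaginary directions. So $\tau=0$. As $\tilde\Gamma$ commutes with $2\pi i\Z^n$, the map $\Gamma$ is injective.

\emph{Step 3: the metric $i\partial\bar\partial u$ on $O+i\R^n$ is complete.} Otherwise, by translation invariance, some path in $O$ of finite length $L$ starts at $0$ and leaves every compact set.

We first bound the metric from below along this path. Suppose that a real Euclidean unit vector $w$ has length $\varepsilon$ at a point of the path. Follow the path to that point, move in the direction $iw$, and return along a translate of the path. This shows that all points $isw$ with $|s|\le1/\varepsilon$ are within distance $2L+1$ of $0$. Hence the ball of radius $2L+2$ about $0$ has volume $\gtrsim1/\varepsilon$. By Step~2, compact parts of this ball embed almost isometrically in a covering of $D$. Bishop's inequality now bounds $\varepsilon$ from below in terms of $L$.

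The path therefore has finite Euclidean length and converges to some $x_0\in\partial O$. Let $l(x)$ be an affine function that is positive on $O$, with $l(x_0)=0$ and $l(0)=2$. On $U(K_t)$ consider
\[
F=l-\varepsilon\log Q\circ\Gamma-\bigl(e^{-\kappa\,d\circ\Gamma}-e^{-\kappa(L+1)}\bigr).
\]
By injectivity there is $r_1>0$ such that $l\ge1$ where $d\circ\Gamma\le r_1$. So $F\ge0$ there, and also where $d\circ\Gamma\ge L+1$. For $t>1+1/\varepsilon$, we have $F\ge0$ on the boundary of $U(K_t)$ far out in the sequence.

By Laplacian comparison we can fix $\kappa$ so that $\Delta e^{-\kappa d}\ge e^{-\kappa d}$ in the barrier sense on $\{d\ge r_1\}$. The function $l$ is harmonic and $\Delta\log Q$ is constant. For small $\varepsilon$ we get $\Delta F<0$ where $r_1<d\circ\Gamma<L+1$. Hence $F\ge0$ everywhere. Passing to the limit along the sequence and then letting $\varepsilon\to0$, we find $l\ge e^{-\kappa L}-e^{-\kappa(L+1)}$ on the path. This contradicts $l(x_0)=0$.

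\emph{Step 4: the universal bound.} By (K1), the set $O\cap(-O)$ cannot contain ellipsoids of arbitrarily large volume, so it is bounded. Let $2B'$ be its John ellipsoid. On $\overline{U(B')}$ we have $(i\partial\bar\partial u)^n\lesssim\omega_{B'}^n$, again by (K1).

For each real vector $w$ there is an affine function $l$, positive on $O$, with $l(0)=1$ and $|dl(w)|\gtrsim|w|_{B'}$. We have $l\le2$ on $\overline{B'}$. By Step~3 and (K3), $dl$ has bounded length there. Thus $i\partial\bar\partial u\gtrsim\omega_{B'}$, and the bound on the determinant gives the opposite inequality. The constants in this step depend only on $n$. Far out in the sequence, $(\Gamma,B')$ is therefore an $A_0(n)$-chart, and the remaining assertions hold by construction.
\end{proof}

\section{Chains}\label{sec:chains}

We now describe the structure formed by the transition maps of successive charts. For a sequence of ellipsoids $B_j$ we abbreviate $|\cdot|_j=|\cdot|_{B_j}$ and $\lambda_k(j)=\lambda_k(B_j)$.

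\begin{defi}\label{def:chain}
A \emph{chain} of size $S$ with constant $C$ consists of a finite or infinite sequence of ellipsoids $B_j$ and standard maps $\gamma_{ij}:U(B_i/C)\to X$ for $i\le j$, with $\gamma_{ii}=\id$, such that
\begin{enumerate}
\item $\lambda_1(j)\ge S/C$, $B_i\subset CB_j$ for $i\le j$, and $B_{j+1}\subset CB_j$;
\item $|\gamma_{ij}-\id|_j\le CS^{-1/2}$, and $\gamma_{hj}\circ\gamma_{ih}=\gamma_{ij}$ near $T$ for $i\le h\le j$;
\item the Jacobian $J_{ij}$ of $\gamma_{ij}$ satisfies $C^{-1}\le|J_{ij}|\le C$.
\end{enumerate}
\end{defi}

We always take $S$ large in terms of all the constants in use. For small $c$, the maps $\gamma_{ij}$ then send $U(cB_i)$ into $U(2CcB_j)$. On these tubes they satisfy the composition rule and are uniformly Lipschitz from $|\cdot|_i$ to $|\cdot|_j$.

Suppose that a positive function $\mu$ on the indices satisfies $\mu(h)\lesssim\mu(h')$ for $h\le h'$ and $\mu(h+1)\lesssim\mu(h)$. The \emph{dyadic subdivision} $i=i_0<\dots<i_p=j$ for $\mu$ is obtained by letting $i_{s+1}$ be the first index after $i_s$ with $\mu\ge2\mu(i_s)$, or $j$ if there is none. Then $\mu\asymp\mu(i_s)$ on $[i_s,i_{s+1}]$, and $\mu(i_s)\ge2^s\mu(i)$ for $s<p$.

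\begin{lemma}\label{lem:flag}
Consider a chain and indices $i\le j$. Let $m_1,\dots,m_k$ be independent integral covectors, $0\le k\le n$, and put $\eta=\bigwedge_l(m_l\cdot d\zeta)$. Let $\mu(h)$ be the least $h$-norm of an integral covector outside their span, with $\mu=\infty$ if $k=n$. Assume that $|m_l|_h\lesssim\mu(h)$ for all $l$ and $i\le h\le j$. Then
\[
\bigl|J_{ij}^{-1}\gamma_{ij}^*\eta-\eta\bigr|_i\lesssim e^{-c\mu(i)}\quad\text{on }U(cB_i).
\]
\end{lemma}
\begin{proof}
We use descending induction on $k$. For $k=n$ the left side vanishes.

Let $k<n$, and suppose first that $\mu\asymp\mu(i)$ on $[i,j]$. Let $m_{k+1}$ realise $\mu(j)$, and put $\eta'=\eta\wedge(m_{k+1}\cdot d\zeta)$. The induction hypothesis applies to $\eta'$ and gives
\[
\gamma_{ij}^*\eta'=J_{ij}\eta'+O(e^{-c\mu(i)}).
\]
Choose a real vector $v$ with $m_l\cdot v=0$ for $l\le k$, $m_{k+1}\cdot v=1$ and $|v|_i=|\eta|_i/|\eta'|_i$. By \eqref{eq:mink}, $|v|_i\lesssim\mu(i)^k$. The functions $m_l\cdot(\gamma_{ij}-\id)$, $l\le k+1$, are $O(\mu(i))$. Their derivatives along $v$ involve only exponents of norm at least $\mu(i)$. By Lemma~\ref{lem:laurent}(1), these derivatives are $O(e^{-c\mu(i)})$. Contracting the displayed identity with $v$ proves the assertion in this case.

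In general, take the dyadic subdivision for $\mu$ and put $\eta_h=J_{ih}^{-1}\gamma_{ih}^*\eta$. Then
\begin{equation}\label{eq:tele}
\eta_{h'}-\eta_h=J_{ih}^{-1}\gamma_{ih}^*\bigl(J_{hh'}^{-1}\gamma_{hh'}^*\eta-\eta\bigr).
\end{equation}
For $h=i_s$ and $h'=i_{s+1}$ the right side is $O(e^{-c\mu(i_s)})$ on a fixed tube $U(cB_i)$. Sum over $s$.
\end{proof}

\section{Persistence of charts}\label{sec:persistence}

This section is devoted to the following result.

\begin{thm}[Persistence Theorem]\label{thm:persist}
Let $\rho$ be a smooth strictly plurisubharmonic exhaustion of $X$, and let $D(t)$ be the component of $\{\rho<t\}$ containing $0$. Let $f:U_S\to D(t_0)$ be a standard biholomorphism with $f(0)=0$, where $S$ is sufficiently large in terms of $n$.

Then there are times $t_0<t_1<\dots\to\infty$ and $A_0$-charts $(g_j,B_j)$ of $D(t_j)$ whose transition maps $\gamma_{ij}=g_j^{-1}\circ g_i$ form a chain of size $S$ with constant $C_0(n)$. Moreover $B_0\asymp\{|x|<S\}$ and $f(U_{cS})\subset g_0(U(B_0))$. The times may be required to include any given value $t>t_0$.
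\end{thm}

By uniqueness, the K\"ahler--Einstein metric of $U_S$ is induced, after scaling, by the translation invariant one on the tube in $\C^n$ over the unit ball. So $f$ restricts to an $A_1$-chart on $U_{S/2}$, with $A_1=A_1(n)$. We may assume $A_1\ge2A_0$. A chart is called \emph{renewed} if it is obtained from an $A_1$-chart by Theorem~\ref{thm:renewal}. It comes with the data of Section~\ref{subsec:frame}, and all associated constants depend only on $n$.

\begin{prop}\label{prop:improve}
There is $C_0=C_0(n)$ with the following property. Let $(g_j,B_j)$ be renewed charts of increasing domains $D_j$, with $\lambda_1(0)\gtrsim S$ and $B_{j+1}\asymp B_j$, the constants depending only on $n$. Suppose that their transition maps form a chain of size $S$ with some constant $C_1$, and that $S$ is sufficiently large in terms of $C_1$. Then they form a chain with constant $C_0$.
\end{prop}

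\begin{proof}[Proof of Theorem~\ref{thm:persist}, assuming Proposition~\ref{prop:improve}]
Let $(g_0,B_0)$ be the renewal of $f|_{U_{S/2}}$. Fix an unbounded discrete set of times containing the prescribed value. Suppose that the charts up to index $j$ form a chain with constant $C_0$.

Let $t_{j+1}$ be the largest time such that $(g_j,B_j)$ is a $2A_0$-chart of $D(t)$ for all $t\in[t_j,t_{j+1}]$, but stop earlier if the next time of the fixed set is reached. By Lemma~\ref{lem:cont} this is well defined and $t_{j+1}>t_j$. Since $\lambda_1(j)\ge S/C_0$, we may renew the chart in $D(t_{j+1})$. Composing with $\gamma_{j,j+1}$ and using Lemma~\ref{lem:laurent}(2), we get a chain up to index $j+1$ with a constant $C_1$ depending only on $C_0$ and $n$. The proposition restores the constant $C_0$.

Suppose $t_j\to t<\infty$. The $j$-th chart lies within bounded $\omega_{t_j}$-distance of $0$. By Lemma~\ref{lem:cont} and the completeness of $\omega_t$, all charts lie in one compact subset of $D(t)$. On this set $\omega_{t_{j+1}}/\omega_{t_j}\to1$, contrary to the choice of $t_{j+1}$.
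\end{proof}

\subsection{Reduction to a bound for the volume form}
We turn to the proof of Proposition~\ref{prop:improve}. From now on, constants are independent of $C_1$ unless we say otherwise. Fix $i$ and write $g=g_i$, $B=B_i$. For $j\ge i$, let $\omega_j$ be the metric of $D_j$, let $d\xi_j,Q_j$ be the data of the $j$-th chart, and define functions on $U(B)$ by
\[
g^*\omega_j^n=e^{\varphi_j}\omega_{B_j}^n,\qquad g^*\det d\xi_j=J_j\det d\zeta .
\]
The function $\varphi_j$ is plurisubharmonic. The function $J_j$ is meromorphic and equals $J_{ij}$ near $T$. By Lemma~\ref{lem:laurent}, $J_j$ is close to $1$ on $T$. Since $g(T)$ lies in the $j$-th chart,
\begin{equation}\label{eq:onT}
|\varphi_j|\lesssim1\quad\text{and}\quad Q_j\circ g\gtrsim1\quad\text{on }T .
\end{equation}

Let $f_{j,a}$ be the coefficient of the pull-back by $g$ of the section $\sigma_a$ of the $j$-th chart, with respect to a constant frame of unit $\omega_{B_j}$-length. Put $H_j=f_{j,0}\cdots f_{j,n}J_j$; up to a factor $\asymp1$, this is the coefficient of $g^*W$. These functions are holomorphic on $B+i\R^n$ and have periodic modulus, and
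\begin{equation}\label{eq:coeff}
|f_{j,a}|,\ |H_j|\lesssim e^{C\varphi_j^+}\ \text{ on }U(B),\qquad |f_{j,a}|,\ |H_j|\asymp1\ \text{ on }T .
\end{equation}

With the convention $\lambda_0(j)=e$, we shall prove for $k=n,\dots,0$ that there is $r_k=r_k(n)>0$ with
\begin{equation}\label{eq:Pk}
\sup_{U(r_kB)}\varphi_j\lesssim\log\lambda_k(j)\qquad\text{for all }j\ge i. \tag{$P_k$}
\end{equation}

The statement $(P_0)$ implies the proposition. Indeed, by \eqref{eq:coeff} and Cauchy's estimates it gives $|f_{j,a}|\asymp|H_j|\asymp1$ on $U(cB)$. There, $|J_j|\asymp1$, and $g^*d\xi_j$ is holomorphic and bounded as a map from $|\cdot|_i$ to $|\cdot|_j$. Its primitive continues $\gamma_{ij}$ and, for smaller $c$, maps $U(cB)$ into $U(B_j)$. By the identity theorem $g=g_j\circ\gamma_{ij}$ on this tube. Lemma~\ref{lem:laurent}(2) now gives the remaining conditions of Definition~\ref{def:chain}, with a constant depending only on $n$.

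The statement $(P_n)$ follows from (K1) and \eqref{eq:mink}, with $r_n=1/2$. Assume $(P_{k+1})$, fix $j$, and write $\lambda_l=\lambda_l(j)$. If $\lambda_{k+1}\le\lambda_k^2$, the desired bound already holds. So assume $\lambda_{k+1}>\lambda_k^2$.

Let $m_1,\dots,m_k$ realise $\lambda_1,\dots,\lambda_k$. Let $E$ be their common kernel and $\eta=\bigwedge_l(m_l\cdot d\zeta)$. By \eqref{eq:mink} there is a decomposable $k$-vector $v$ with $|v|_B=1$ and $|\eta(v)|\ge1$. Define meromorphic functions on $U(B)$ by
\[
\alpha_h=J_h^{-1}\,g^*\Bigl(\bigwedge_{l\le k}m_l\cdot d\xi_h\Bigr)(v),\qquad i\le h\le j .
\]

\subsection{A lower bound for $\alpha_j$}

\begin{lemma}\label{lem:alpha}
$\displaystyle\av_{U(r_{k+1}B/4)}\log^+\frac1{|\alpha_j|}\lesssim\log\lambda_k$.
\end{lemma}
\begin{proof}
Put $\mu(h)=\lambda_{k+1}(h)$. Let $h_0\ge i$ be the least index such that $\mu\ge\lambda_k^2$ on $[h_0,j]$. On this interval $|m_l|_h\le C_1\lambda_k<\mu(h)$. Hence $\mu$ agrees there with the function in Lemma~\ref{lem:flag}, and the hypothesis of that lemma holds.

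For $h\in[h_0,j]$ put $F_h=\alpha_hH_h$. The forms $g^*(m_l\cdot d\xi_h)$ are combinations of the $d\log f_{h,a}$ with coefficients $O(\mu(h))$, and each $d\log f_{h,a}$ occurs at most once in a term of their wedge product. So $F_h$ is a polynomial in the $f_{h,a}$ and their first derivatives. By $(P_{k+1})$ and \eqref{eq:coeff},
\[
|F_h|,\ |H_h|\le\mu(h)^C\quad\text{on }U(r_{k+1}B/2).
\]
On $T$ we have $F_h=f_{h,0}\cdots f_{h,n}\,(\gamma_{ih}^*\eta)(v)$, so $\sup_T|F_h|\gtrsim1$ by Lemma~\ref{lem:laurent}(3). By Lemma~\ref{lem:psh}(2), the functions $\log|F_h|$ and $\log|H_h|$ have quadratic mean $O(\log\mu(h))$ on $U(r_{k+1}B/4)$.

This proves the asserted bound with $\alpha_{h_0}$ in place of $\alpha_j$. For if $h_0>i$, then $\mu(h_0)\lesssim\lambda_k^2$, and if $h_0=i$, then $\alpha_{h_0}$ is the constant $\eta(v)$.

Now let $h<h'$ be consecutive points of the dyadic subdivision of $[h_0,j]$, and put $\mu=\mu(h)$. By Lemma~\ref{lem:flag} and \eqref{eq:tele}, $|\alpha_h-\alpha_{h'}|\le e^{-c_1\mu}$ on $T$, where $c_1$ depends on $C_1$. Apply Lemma~\ref{lem:psh}(1) to the logarithm of $|F_hH_{h'}-F_{h'}H_h|$. This function is then at most $e^{-c_1\mu/3}$ on $U(r_{k+1}B/4)$. With $Y=-\log|F_{h'}H_h|$ we obtain
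\[
\log^+|\alpha_h/\alpha_{h'}|\le\log\bigl(1+e^{Y-c_1\mu/3}\bigr)\lesssim e^{-c_1\mu/6}+\frac{Y^2}{c_1\mu}.
\]
The average of the right side is $O\bigl((\log\mu)^2/(c_1\mu)\bigr)$. For large $S$, the sum of these terms over the subdivision is at most $1$.
\end{proof}

\subsection{Extension along the long directions}
We drop the index $j$ from $D,\omega,\xi,Q,\varphi,\alpha$ and put $\ell=\log\lambda_{k+1}$. Let $\varepsilon>0$ be a small constant, to be chosen in terms of $n$. In this subsection $B$ is replaced by $\varepsilon r_{k+1}B/4$, and dependence on $\varepsilon$ is shown explicitly. Put
\[
M(r)=2+\sup_{U(rB)}\varphi^+ .
\]
By $(P_{k+1})$, \eqref{eq:onT} and Lemma~\ref{lem:psh}(1), we have $M(1)\lesssim\varepsilon\ell$ for large $S$.

\begin{lemma}\label{lem:recursion}
There are $C,p$ depending only on $n$, and a number $L=C_\varepsilon\log\lambda_k\ge1$, such that for $1/2\le r\le1$ and $0<\delta<1/8$,
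\[
M(r-3\delta)\le C\delta^{-p}\Bigl(L+\log M(r)+\frac{M(r)^2}{\ell}\Bigr).
\]
\end{lemma}

\begin{proof}
Write $M=M(r)$ and $\kappa=1/(4n+4)$.

\emph{Step 1: a barrier.} Let $V$ be the component containing $T$ of the set
\[
\{q\in U(rB):Q(g(q))>e^{-\kappa\ell}\}.
\]
Define $b=-1$ on $U(rB)\setminus V$, and on $V$ put
\[
b=\max\Bigl(-1,\ \frac{\log Q\circ g+N(\varphi-M)/2}{\kappa\ell}\Bigr).
\]
The second entry is plurisubharmonic by (F1), and it is less than $-1$ on $\partial V\cap U(rB)$. So $b$ is continuous and plurisubharmonic, with values in $[-1,0]$. By \eqref{eq:onT} and Lemma~\ref{lem:psh}(2),
\begin{equation}\label{eq:b}
\av_{U(rB)}|b|\lesssim M/\ell .
\end{equation}

\emph{Step 2: the flow.} Let $t$ denote a vector of $E\otimes\C$, measured in $|\cdot|_j$. By (F2), the point $\Psi(q,t)=g(q)+t$ is defined for $q\in V$ and $|t|\le\lambda_{k+1}^{-1/2}$. If such a $t$ lies in $2\pi i\Z^n$, then $\Psi(q,t)=g(q)$ for $q$ near $T$, because $g_j^*d\xi=d\zeta$. As $V$ is connected, the same holds for all $q\in V$. The torus $T_E$ has diameter $O(1/\lambda_{k+1})$ by Lemma~\ref{lem:diam}. Hence $\Psi$ descends to the product of $V$ with a neighbourhood of $T_E$ in its complexification. For $q\in T$ it extends, inside the $j$-th chart, to $|\re t|\le1/2$.

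Let $\hat\Psi(q,t)\in K_D^{-1}$ be the image under $\Psi(\cdot,t)$ of a fixed constant $n$-vector of unit $\omega_{B_j}$-length. Put $\hat\varphi=\log|\hat\Psi|^2$. This function is plurisubharmonic, $\hat\varphi(q,0)=\varphi(q)$, and $i\partial\bar\partial\hat\varphi=\Psi^*\omega$ wherever it is finite.

The flow preserves $\det d\xi$, and by (F2) the norm of this form changes by a bounded factor along $T_E$. So there is $M_1\asymp M$ with $\hat\varphi\le M_1$ on
\[
(V\times T_E)\ \cup\ \bigl(T\times\{|\re t|\le1/2\}\bigr).
\]
By (F1), the closure $Z$ of the image of this set under $\hat\Psi$ is compact in the total space of $K_D^{-1}$, which is a Stein manifold.

\emph{Step 3: Hartogs extension.} Let $F$ be holomorphic on $K_D^{-1}$ with $|F|\le1$ on $Z$. Expand $F\circ\hat\Psi=\sum_m c_m(q)e^{m\cdot t}$, where $m$ runs over the characters of $T_E$. Then $|c_m|\le1$ on $V$ and $|c_m|\le e^{-|m|/2}$ on $T$. For $m\neq0$ the function
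\[
\max\Bigl(0,\ \frac2{|m|}\log|c_m|+1+b\Bigr),
\]
extended by $0$ outside $V$, is plurisubharmonic on $U(rB)$. It is at most $1$ and vanishes on $T$, so it is at most $|x|_B/r$. Consequently
\[
|c_m|\le e^{-\delta|m|/4}\quad\text{on}\quad V'=\{|x|_B<r-\delta,\ b>-\delta/2\}.
\]
The series therefore converges on $V'\times\{|\re t|<\delta/8\}$, with a bound independent of $F$. Applying this to the coordinates of a closed embedding of $K_D^{-1}$, we extend $\hat\Psi$ to that set. Applying it to powers of $F$, we see that the extension takes values in the holomorphic hull of $Z$. In a Stein manifold this hull equals the plurisubharmonic hull. Hence $\hat\varphi\le M_1$ on the larger set as well.

\emph{Step 4: the mass estimate.} The function
\[
u=\max\bigl(\hat\varphi+8M_1b/\delta,\ -M_1\bigr)
\]
equals $-M_1$ where $b\le-\delta/4$. So it extends to a plurisubharmonic function on $U((r-\delta)B)\times\{|\re t|<\delta/8\}$ with $|u|\le M_1$. On the open set $\{b>-\delta/8,\ \hat\varphi>0\}$ the first entry is the larger one, and thus $(i\partial\bar\partial u)^n\ge(\Psi^*\omega)^n$ there.

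Let $w$ be an $(n-k)$-vector of $E$ with $|w|_j=1$. Near $t=0$ we have $\Psi^*d\xi=g^*d\xi+dt$. Evaluating $\det d\xi$ gives
\[
\Psi_*(v\wedge w)=\pm|\eta|_j^{-1}\alpha(q)\,\hat\Psi ,
\]
and this persists under analytic continuation in $t$. Since $|\eta|_j\le\lambda_k^k$, the trace of $(\Psi^*\omega)^n$ for the flat product metric is at least $c_\varepsilon\lambda_k^{-2k}|\alpha|^2e^{\hat\varphi}$.

Apply the Chern--Levine--Nirenberg inequality \cite[Ch.~III]{De} to $u$ on balls of radius $\delta/16$ centred at points $(q,0)$ with $q\in U((r-2\delta)B)$. It bounds the integral of $|\alpha|^2(e^{\hat\varphi}-1)^+$ over the part of such a ball where $b>-\delta/8$. The function $(e^{\hat\varphi}-1)^+$ is subharmonic in $t$, while $\alpha$ and $b$ do not depend on $t$. So we may pass to $t=0$ by the sub-mean value inequality. With $U'=U((r-2\delta)B)$, the result is
\begin{equation}\label{eq:mass}
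\av_{U'}\ \mathbf 1_{\{b>-\delta/8\}}\,|\alpha|^2(e^\varphi-1)^+\le C_\varepsilon\,\delta^{-C}\lambda_k^{2k}M^n .
\end{equation}

\emph{Step 5: conclusion.} On $\{b>-\delta/8\}$ we use
\[
\varphi^+\le\log\bigl(1+|\alpha|^2(e^\varphi-1)^+\bigr)+2\log^+(1/|\alpha|),
\]
together with Jensen's inequality, \eqref{eq:mass} and Lemma~\ref{lem:alpha}. The complement has relative measure $O(M/(\delta\ell))$ by \eqref{eq:b}, and $\varphi^+\le M$ on it. Hence
\[
\av_{U'}\varphi^+\lesssim L+\log M+\log(1/\delta)+\frac{M^2}{\delta\ell}.
\]
Lemma~\ref{lem:psh}(3) completes the proof.
\end{proof}

\subsection{End of the proof of Proposition~\ref{prop:improve}}
By Lemma~\ref{lem:recursion}, an inequality $M(r)\le2^{s+1}L$ with $r\ge1/2$ and $s\ge1$ implies $M(r-\delta_s)\le2^sL$, provided that
\[
\delta_s=C\bigl(s2^{-s}+2^sL/\ell\bigr)^{1/p}
\]
is less than $3/8$. Here $C$ does not depend on $\varepsilon$. Start from $M(1)\lesssim\varepsilon\ell$ and lower $s$ one step at a time down to a value $s_0$. Only indices with $2^sL\lesssim\varepsilon\ell$ occur. The sum of the corresponding $\delta_s$ is less than $1/4$ if $s_0$ is large and $\varepsilon$ is small, both in terms of $n$. With these choices $M(1/2)\le2^{s_0}L\lesssim\log\lambda_k$. This proves $(P_k)$, and with it the proposition. \qed

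\section{Straightening a chain by shears}\label{sec:straight}

Consider a chain, and a compact subgroup $G\subset X\rtimes\GL_n(\Z)$ that preserves every $U(B_j)$ and commutes with every $\gamma_{ij}$. For Theorem~\ref{thm:runge}, the group is trivial.

Let $E\subset\R^n$ be a $G$-invariant rational subspace. Let $P$ be a $G$-equivariant, $T_E$-invariant Laurent polynomial with values in $E\otimes\C$. Its exponents vanish on $E$, so $\id+P$ is a product of commuting shears. Let $\mathcal S_G$ be the group generated by all such maps.

\begin{thm}[Straightening Theorem]\label{thm:straight}
There are $c,R>0$, depending only on $n$ and the constant of the chain, such that the following holds for large $S$. For all indices $i\le J$ there is $\Theta\in\mathcal S_G$ with
\[
\Theta\circ\gamma_{iJ}\bigl(U(cB_i)\bigr)\subset U(RB_i).
\]
\end{thm}

\begin{lemma}\label{lem:approx}
Let $C$ be the constant of the chain. There is $c>0$ such that, for $h\le J$ and $\Theta\in\Aut(X)$, every holomorphic function on $U(B_h/C)$ is a uniform limit on $U(cB_h)$ of Laurent polynomials in $\Theta\circ\gamma_{hJ}$.
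\end{lemma}
\begin{proof}
Since $B_{h+1}\asymp B_h$, the map $\gamma_{h,h+1}$ is close to the identity in $|\cdot|_h$. It has a holomorphic inverse on $U(B_h/2C)$, and this tube contains the image of $\overline{U(B_h/4C)}$. By Laurent expansion, the given function is a uniform limit on $U(B_h/4C)$ of Laurent polynomials in $\gamma_{h,h+1}$. For small $c$ we have $\gamma_{hh'}(U(cB_h))\subset U(B_{h'}/4C)$ for all $h'\ge h$, so this step can be repeated up to $J$. Finally, a Laurent polynomial composed with $\Theta^{-1}$ is entire.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:straight}]
Fix $J$. Neighbourhoods of sets at index $h$ are closed and are taken in $|\cdot|_h$. We write $\Theta'\equiv\Theta\pmod E$ if $\re(\Theta'-\Theta)$ takes values in $E$. We prove the following by descending induction on $k$.

\begin{claim}
For all $A,R\ge1$ there are $c,L,R'$, with $c$ and $L$ independent of $R$, such that the following holds for large $S$. Let $i\le j\le J$. Let $\Lambda$ be the span of all integral covectors whose $j$-norm is at most some given number, let $k=\dim\Lambda$, and let $E$ be the kernel of $\Lambda$. Assume $\lambda_l(j)\le A\lambda_l(i)$ for $l\le k$. Put $\varepsilon(h)=\lambda_{k+1}(h)^{-1/(4n)}$, with $\varepsilon=0$ if $k=n$.

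Let $V\subset U(cB_i)$ be compact and $G$-invariant. Let $\Theta\in\mathcal S_G$ be such that $\Theta\circ\gamma_{jJ}$ maps the $L\varepsilon(i)$-neighbourhood of $\gamma_{ij}(V)$ into $U(RB_j)$. Then there is $\Theta'\in\mathcal S_G$ with $\Theta'\equiv\Theta\pmod E$ and $\Theta'\circ\gamma_{iJ}(V)\subset U(R'B_i)$.
\end{claim}

The theorem is the case $k=0$, $j=J$, $\Theta=\id$.

Let $m_1,\dots,m_k$ realise the first $k$ minima at index $j$; they span $\Lambda$. For $h\in[i,j]$ we have $|m_l|_h\lesssim\lambda_l(h)$, and \eqref{eq:mink} gives $|\bigwedge m_l|_h\gtrsim|\bigwedge m_l|_j$. Since also $|\cdot|_h\lesssim|\cdot|_j$ on covectors,
\begin{equation}\label{eq:stall}
|\cdot|_h\asymp|\cdot|_j\quad\text{on }\Lambda\text{ and on }\R^n/E .
\end{equation}
For $k=n$ this proves the Claim, with $\Theta'=\Theta$.

Let $k<n$, and take the dyadic subdivision $i=i_0<\dots<i_p=j$ for $\lambda_{k+1}$. Let $\Lambda_s$ be the span of the integral covectors of $i_{s+1}$-norm at most $C\lambda_{k+1}(i_{s+1})$. For suitable $C$ it strictly contains $\Lambda$. The induction hypothesis applies to $\Lambda_s$ on $[i_s,i_{s+1}]$, with constants $c',L'$ independent of $s$.

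Put $V_0=V$. Let $V_s^+$ be the $\varepsilon(i_s)$-neighbourhood of $V_s$, and let $V_{s+1}$ be the $L'\varepsilon(i_s)$-neighbourhood of $\gamma_{i_si_{s+1}}(V_s^+)$. We have $\sum_s\varepsilon(i_s)\lesssim\varepsilon(i)$, and the maps between any two indices are uniformly Lipschitz. Hence, for $h\ge i_s$, the set $\gamma_{i_sh}(V_s^+)$ lies within $O(\varepsilon(i))$ of $\gamma_{ih}(V)$. We take the implied constant as $L$, and we choose $c$ so that all $V_s^+$ lie in the tubes required by the induction hypothesis and by Lemma~\ref{lem:approx}.

By \eqref{eq:stall} and the assumption on $\Theta$, any $\Theta'\equiv\Theta\pmod E$ satisfies
\begin{equation}\label{eq:base}
\bigl|\re\,\Theta'\circ\gamma_{i_sJ}\bmod E\bigr|_{i_s}\le CR\quad\text{on }V_s ,
\end{equation}
where $C\ge1$. Put $R_1=CR+3$. Starting with $\Theta_p=\Theta$, we construct $\Theta_s\equiv\Theta\pmod E$ with $\Theta_s\circ\gamma_{i_sJ}(V_s)\subset U(R_1B_{i_s})$. Then $\Theta_0$ proves the Claim.

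Suppose $\Theta_{s+1}$ is given. Write $h=i_s$ and $\varepsilon=\varepsilon(h)$. By the induction hypothesis there is $\Theta''\equiv\Theta\pmod E$ such that $\phi=\Theta''\circ\gamma_{hJ}$ maps $V_s^+$ into $U(R_1'B_h)$, with $R_1'$ independent of $s$. It remains to bring the bound back down to $R_1$.

On the $\varepsilon/2$-neighbourhood of $V_s$, the first and second derivatives of $\phi$ are $O(\varepsilon^{-1})$ and $O(\varepsilon^{-2})$, and its Jacobian has modulus $\asymp1$. By the inverse function theorem, $\phi(V_s^+)$ contains the $c\varepsilon^{2n}$-neighbourhood of $\phi(V_s)$.

Let $u$ be the $B_h$-orthogonal projection of $\phi-\id$ to $E\otimes\C$. By Lemma~\ref{lem:approx} there is a Laurent polynomial $P$ with values in $E\otimes\C$ and $|\re(P\circ\phi-u)|_h\le1/2$ on $V_s^+$. Since $\re u$ is equivariant, we may average and assume that $P$ is equivariant. Now $\re P$ is bounded on $\phi(V_s^+)$, and $T_E$ has diameter $O(1/\lambda_{k+1}(h))=O(\varepsilon^{4n})$ by Lemma~\ref{lem:diam}. So the average $P_0$ of $P$ over $T_E$ satisfies
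\[
|P-P_0|_h\lesssim\varepsilon^{-2n}\varepsilon^{4n}\quad\text{on }\phi(V_s),
\]
which is at most $1/2$ for large $S$.

Put $\Theta_s=(\id-P_0)\circ\Theta''$. On $V_s$, the $E$-component of $\re\,\Theta_s\circ\gamma_{hJ}$ is the $E$-component of $x$ plus $\re(u-P_0\circ\phi)$, and so has norm at most $2$. The orthogonal component is bounded by \eqref{eq:base}. This gives the bound $R_1$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:runge}]
After a translation we have $f(0)=0$. Since $f(U_S)$ is Stein and Runge, the set $f(\overline{U_{2S/3}})$ is $\mathcal O(X)$-convex. So some smooth strictly plurisubharmonic exhaustion $\rho_1$ is negative on it and positive outside $f(U_{3S/4})$. Patch $|x\circ f^{-1}|^2$ with a large multiple of $\rho_1$ by a regularised maximum. This gives a strictly plurisubharmonic exhaustion with $f(U_{S/2})$ as a sublevel set. By Remark~\ref{rem:glue} we may assume that some $U_R$ is a sublevel set as well.

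Apply Theorem~\ref{thm:persist}, and stop at an index $J$ with $D(t_J)=U_R$. Let $B_{J+1}$ be the ball of radius $R$. By Lemma~\ref{lem:laurent}(2), $B_J\subset B_{J+1}$, and the derivative of $g_J-\id$ at $0$ is small as a map from $|\cdot|_J$ to $|\cdot|_{J+1}$. The K\"ahler--Einstein metric of $U_R$ at $0$ is comparable to $\omega_{B_{J+1}}$. As $g_J$ is an $A_0$-chart, it follows that $B_J\asymp B_{J+1}$. We may therefore append $B_{J+1}$ to the chain, with $\gamma_{j,J+1}=g_j$.

Theorem~\ref{thm:straight} gives a composition of shears $\Theta$ with $\Theta\circ g_0(U(cB_0))\subset U(CB_0)$. Hence $\Theta\circ f(U_{cS})\subset U_{CS}$, with a smaller $c$. Composing with a translation, we may assume $\Theta(0)=0$. By Lemma~\ref{lem:laurent}(2), $|\Theta\circ f-\id|\lesssim Se^{-cS/4}$ on $U_{cS/2}$. Decreasing $c$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
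Let $F\in\Aut(X)$. After composing with a monomial map, $F$ acts trivially on $\pi_1(X)$ and is therefore homotopic to the identity. Each $F(U_S)$ is Runge. By Theorem~\ref{thm:runge} there are compositions of shears $\Theta_S$ with $\Theta_S\circ F\to\id$ locally uniformly as $S\to\infty$. The inverses of these automorphisms also converge to the identity, so $\Theta_S^{-1}\to F$.
\end{proof}

\begin{ex}\label{ex:rate}
Let $f(\zeta)=(\zeta_1+e^{-2S}z_1,\zeta_2,\dots,\zeta_n)$. For large $S$ this map is close to the identity on $U_{S+2}$. It embeds $U_S$, and its inverse is holomorphic on $U_{S+1}$, so $f(U_S)$ is Runge. For every composition of shears $\Theta$, the Jacobian of $\Theta\circ f$ at $0$ is $1+e^{-2S}$. Thus the error in Theorem~\ref{thm:runge} is optimal up to the value of $c$.
\end{ex}

\part{Applications}

\section{Components of the automorphism group}

\begin{cor}\label{cor:components}
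The identity component of $\Aut(X)$ is the closure of the group generated by the shears, and the group of components is $\GL_n(\Z)$. Every automorphism $F$ satisfies $F^*\Omega=\pm\Omega$.
\end{cor}
\begin{proof}
The action on $\pi_1(X)$ defines a locally constant surjective homomorphism $\Aut(X)\to\GL_n(\Z)$. By the proof of Theorem~\ref{thm:density}, its kernel is the closure of the group generated by the shears. This group is connected and preserves $\Omega$. Monomial maps multiply $\Omega$ by $\pm1$.
\end{proof}

In particular, every complete holomorphic vector field on $X$ is divergence free, so $X$ does not have the density property in the sense of \cite{Va}.

\section{Actions of compact groups}\label{sec:groups}

We prove Theorem~\ref{thm:groups} by making the chain equivariant.

\subsection{The algebraic model}
Let $L:G\to\GL_n(\Z)$ be the action on $\pi_1(X)$. The closed form $\int_GL(k)^{-1}k^*d\zeta\,dk$ has the same periods as $d\zeta$. Its primitive is a standard map $Z:X\to X$ with $Z\circ k=\alpha(k)\circ Z$, where $\alpha$ is a continuous homomorphism to $X\rtimes\GL_n(\Z)$ with linear part $L$. The induced affine action on $\R^n$ has a fixed point. We choose the constant in $Z$ so that this point is $x=0$.

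\subsection{An equivariant chain}
Take $S$ large, with $G\cdot0\subset U_{\sqrt S}$. The function $\int_G|x\circ k|^2dk$ is an invariant strictly plurisubharmonic exhaustion. By Remark~\ref{rem:glue}, there is an exhaustion which has $U_S$ as a sublevel set and whose large sublevel sets are invariant. Apply Theorem~\ref{thm:persist} with $f=\id$, and consider only indices $j$ for which $D(t_j)$ is invariant.

The orbit $G\cdot0$ lies within distance $O(S^{-1/2})$ of $0$ in $D(t_j)$, and $G$ acts by isometries. So the $j$-th chart contains a connected invariant open set which contains $g_j(U(cB_j))$. Apply Lemma~\ref{lem:laurent}(2) to $g_j^{-1}\circ k\circ g_j$, after composing with a translation and with $L(k)^{-1}$. It shows that $L(k)B_j\subset CB_j$ and that
\[
\bigl|g_j^{-1}\circ k\circ g_j-L(k)\bigr|_j\lesssim S^{-1/2}\quad\text{on }U(cB_j/2).
\]
Consequently $\int_GL(k)^{-1}k^*d(g_j^{-1})\,dk$ has a primitive $Z_j$ with $|Z_j\circ g_j-\id|_j\lesssim S^{-1/2}$ on this tube. The map $Z_j$ is equivariant for an affine action with linear part $L$.

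Since $Z_j-Z$ lifts to $\C^n$, this action differs from $\alpha$ by a $\C^n$-valued cocycle, whose real part has $j$-norm $O(S^{-1/2})$. Averaging the cocycle, we can make $Z_j$ equivariant for $\alpha$ by a translation of the same size. Replace $B_j$ by a smaller comparable $L(G)$-invariant ellipsoid, and replace $g_j$ by $Z_j^{-1}$. The new transition maps form a chain that commutes with $\alpha(G)$.

Let $c$ be as in Theorem~\ref{thm:straight}, and put $W_j=g_j(U(cB_j))$. Every compact set $K\subset X$ lies in $g_j(U(cB_j/2))$ for all large $j$. To see this, take a very large $S'$ with $K\subset U_{\sqrt{S'}}$. For large $j$, apply Remark~\ref{rem:glue} and Theorem~\ref{thm:persist} to the pair $U_{S'}\Subset D(t_j)$. They show that $K$ lies within distance $O(S'^{-1/2})$ of $0$ in $D(t_j)$.

\subsection{Proof of Theorem~\ref{thm:groups}}
Write $\mathcal S=\mathcal S_{\alpha(G)}$. By Theorem~\ref{thm:straight} there are $\Theta_{iJ}\in\mathcal S$ such that $\Theta_{iJ}\circ Z_J$ maps $W_i$ into $U(RB_i)$ for all $J\ge i$. By Montel's theorem and a diagonal argument, these maps converge for every $i$ along one sequence $J\to\infty$. The limits $\phi_i:W_i\to X$ are equivariant. They have non-zero Jacobian and are limits of injective maps, so they are injective.

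Pass to a subsequence of the indices $i$ with $W_i\Subset W_{i+1}$. On $\phi_{i+1}(W_i)$, the automorphisms $\Theta_{iJ}\circ\Theta_{i+1,J}^{-1}$ converge to $\phi_i\circ\phi_{i+1}^{-1}$. We can thus choose $\Psi_i\in\mathcal S$ inductively so that $\Psi_{i+1}\circ\phi_{i+1}$ is as close as we wish to $\Psi_i\circ\phi_i$ on $W_{i-1}$. If the errors decrease fast enough, the maps $\Psi_i\circ\phi_i$ converge to a non-degenerate, hence injective, equivariant holomorphic map $\Phi:X\to X$.

Now assume that $G$ acts irreducibly on $H_1(X,\mathbb Q)$. The only invariant rational subspaces are $0$ and $\R^n$, so $\mathcal S$ consists of translations. Then each $\phi_i\circ\phi_{i+1}^{-1}$ is a translation commuting with $\alpha(G)$, and we may take $\Phi$ to agree with $\phi_i$ on $W_i$ up to such a translation. By Lemma~\ref{lem:laurent}(2), $\Phi\circ g_i$ is close to $\id+\Phi(0)$ on $U(cB_i/2)$, in the norm $|\cdot|_i$. Hence $\Phi(X)$ contains $\Phi(0)+U(cB_i/4)$ for all $i$, and it is contained in the union of the sets $\Phi(0)+U(B_i)$.

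Suppose that the inradius of $B_i$ does not tend to infinity. Since $B_i\subset CB_j$ for $i\le j$, some non-zero real covector $a$ then has bounded norms $|a|_i$. The pluriharmonic function $a\cdot\re\Phi$ is bounded on $X$, hence constant. This is impossible, because $\Phi$ is open. So the inradius tends to infinity and $\Phi(X)=X$. \qed

\end{document}
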